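\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{assump}[equation]{Assumption}
\newtheorem{notation}[equation]{Notation}
\newtheorem{eg}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Lie}[1]{\mathfrak{#1}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\On}{\operatorname{O}}
\newcommand{\Symp}{\operatorname{Sp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
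\newcommand{\real}{\mathbb{R}}
\newcommand{\complex}{\mathbb{C}}
\newcommand{\quat}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Cell}{\mathcal{C}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}\ }

\begin{document}

\title[Finite-volume Clifford-Klein forms]
{Finite-volume Clifford-Klein forms \\ and the root spaces of the isotropy group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $H$ be a noncompact, reductive subgroup of a semisimple Lie group~$G$. We prove that if $G/H$ has a Clifford-Klein form of finite volume, then the positive root spaces of~$H$ are complementary, weight by weight, to a minimal parabolic subalgebra of~$\Lie g$. This linear-algebra test applies to every embedding of~$H$, and appears to be new even for compact forms. We also obtain finite-volume counterparts of the obstructions of Kobayashi and Margulis. Together, these results prove the three conjectures of Oh and Witte on finite-volume forms. For even~$n$, they determine all connected subgroups~$H$ for which $\SO(2,n)/H$ has such a form.
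\end{abstract}

\maketitle

\section{Introduction}

\begin{assump}
The letter $G$ always denotes a connected, semisimple, linear Lie group, and names such as $\SO(p,q)$ refer to identity components. We call a subgroup of~$G$ \emph{reductive} if it is closed, connected, and stable under some Cartan involution of~$G$.
\end{assump}

\begin{defn}[{cf.~\cite[\S6]{OW}}] \label{CK-defn}
Let $H$ be a closed, unimodular subgroup of~$G$, so that $G/H$ carries an invariant measure. A \emph{finite-volume Clifford-Klein form} of $G/H$ is a quotient $\Gamma\backslash G/H$, where $\Gamma \subset G$ is discrete and acts properly on $G/H$, and $\Gamma F = G/H$ for some Borel set~$F$ of finite measure. Compact forms are a special case.
\end{defn}

The basic problem is to decide which spaces $G/H$, with $H$ noncompact, have such forms. For compact forms there are many obstructions. They come from cohomological dimension \cite{Kob89,Kob92}, cocycle superrigidity \cite{Zim,LZ}, the opposition involution \cite{Ben}, unitary representations \cite{Mar,Sha}, characteristic classes \cite{Mor,Tho}, Anosov representations \cite{KT}, and sphere bundles \cite{KMT}. Most of these arguments use compactness in an essential way. Oh and Witte \cite[\S6]{OW} began a classification of the finite-volume forms of $\SO(2,n)/H$. They noted that Kobayashi's criterion had no finite-volume counterpart, and they left three cases as conjectures.

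Our main theorem is an obstruction of a different kind, which needs only finite volume.

\begin{notation}
Let $H$ be reductive, and let $\Lie b$ be a maximal $\real$-split abelian subalgebra of~$\Lie h$. For a $\Lie b$-invariant subspace $\Lie w$ of~$\Lie g$ and $\lambda \in \Lie b^*$, we write $\Lie w_\lambda$ for the weight space. An element $v \in \Lie b$ is \emph{generic} if no nonzero weight of~$\Lie b$ on~$\Lie g$ vanishes at~$v$. For $X \in \Lie b$, let $2\rho_H(X)$ be the sum of the positive eigenvalues of $\ad X$ on~$\Lie h$.
\end{notation}

\begin{thm} \label{main}
Let $H$ be a noncompact, reductive subgroup of~$G$, and assume that $G/H$ has a finite-volume Clifford-Klein form. Then there are a generic element $v \in \Lie b$ and a minimal parabolic subalgebra $\Lie p \supset \Lie b$ of~$\Lie g$, such that
\[ \Lie g_\lambda = \Lie h_\lambda \oplus \Lie p_\lambda
\qquad\text{for every $\lambda \in \Lie b^*$ with $\lambda(v) > 0$.} \]
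\end{thm}

Geometrically, a maximal unipotent subgroup of~$H$ must be exactly transverse to a Schubert cell in the flag manifold of~$G$. The condition is restrictive because $\Lie p$ is closed under brackets. For instance, it rules out $\SL(n,\F)/\SL(m,\F)$, for all $n > m \ge 2$ and $\F = \real, \complex, \quat$, in a few lines (see~\ref{SL}). The nonexistence of compact forms of these spaces was a conjecture of Kobayashi. Many of the papers cited above treat cases of it, and it was completed in \cite{KT} and~\cite{KMT}. Here are two further consequences.

\begin{cor} \label{divisible}
Let $H$ be reductive, and assume that $G/H$ has a finite-volume Clifford-Klein form. An integer that divides all restricted root multiplicities of~$G$ also divides those of~$H$. In particular, if $G$ is complex, then each noncompact simple factor of~$\Lie h$ is either complex or isomorphic to $\Lie{sl}(k,\quat)$, $\Lie{so}(2k+1,1)$, or~$\Lie e_{6(-26)}$.
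\end{cor}

For compact forms, the last assertion also follows from the work of Morita \cite{Mor} and Tholozan~\cite{Tho}.

\begin{cor} \label{enlarge}
Let $a \ge b \ge 1$, and let $H \subset G_0 \subset G$ be one of the standard inclusions
\begin{gather*}
\SU(a,b) \subset \SO(2a,2b) \subset \SO(p,q), \qquad
\Symp(a,b) \subset \SU(2a,2b) \subset \SU(p,q), \\
\Symp(a,b) \subset \SO(4a,4b) \subset \SO(p,q).
\end{gather*}
If $G \neq G_0$, then $G/H$ has no finite-volume Clifford-Klein form.
\end{cor}

For $b = 1$, the space $G_0/H$ does have compact forms \cite{Kul,Kob89}. Kassel and Tholozan \cite{KT} proved the compact case of Corollary~\ref{enlarge} when $b=1$ and $q = 2$. That case includes \cite[Conj.~1.8]{OW}.

We turn to the counterpart of Kobayashi's criterion \cite[Thm.~1.5]{Kob92}. It compares volume growth, instead of dimension.

\begin{defn}
Let $\mu \colon G \to \Lie a^+$ be the Cartan projection. For a closed subgroup~$L$ of~$G$, for $X \in \Lie a$, and for $R > 0$, let $\vol_L(X,R)$ be the left Haar measure of $\{\, l \in L : \|\mu(l) - X\| \le R \,\}$. We say that $L$ \emph{outgrows}~$H$ if there is some~$R$, such that, for every $\epsilon > 0$, the inequality $\vol_H(X,1) \le \epsilon \vol_L(X,R)$ holds for all~$X$ outside a bounded set.
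\end{defn}

\begin{thm} \label{growth}
Let $H$ and $L$ be closed subgroups of~$G$, with $H$ unimodular and noncompact. If $L \subset CHC$ for some compact set~$C$, and $L$ outgrows~$H$, then $G/H$ has no finite-volume Clifford-Klein form.
\end{thm}

As an application, Kobayashi's restriction on indefinite Grassmannians extends to finite volume (see~\ref{Grassmann}). The obstruction of Margulis \cite[Thm.~3.1]{Mar} also extends, with only a small change in its proof. Let $K$ be a maximal compact subgroup of~$G$. A closed subgroup $H$ is \emph{$(G,K)$-tempered} if there is some $q \in L^1(H)$, such that $|\langle \pi(h) f, f\rangle| \le q(h) \|f\|^2$ for every $K$-fixed vector~$f$ in every unitary representation~$\pi$ of~$G$ that has no nonzero invariant vectors.

\begin{thm} \label{tempered}
If $H$ is closed, unimodular, noncompact, and $(G,K)$-tempered, then $G/H$ has no finite-volume Clifford-Klein form.
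\end{thm}

Write $d(H)$ for the codimension in~$H$ of a maximal compact subgroup, and $L_5 \subset \SO(2,3)$ for the image of the irreducible $5$-dimensional representation of $\SL(2,\real)$. The conjectures following \cite[Thm.~6.2]{OW} assert that there are no finite-volume forms of $\SO(2,2m+1)/\SU(1,m)$, of $\SO(2,n)/L_5$, or of $\SO(2,n)/H$ when $d(H) = 1$. We prove all three, and obtain the following classification.

\begin{thm} \label{SO2n}
Let $G = \SO(2,n)$, with $n \ge 3$, and let $H \neq G$ be a closed, connected, unimodular, noncompact subgroup.
\begin{enumerate}
\item For even~$n$, the following are equivalent:
\begin{enumerate}
\item $G/H$ has a finite-volume Clifford-Klein form;
\item $G/H$ has a compact Clifford-Klein form;
\item \label{SO2n-list} $H$ has a co-compact normal subgroup that is conjugate under $\On(2,n)$ to $\SO(1,n)$ or $\SU(1,n/2)$.
\end{enumerate}
\item For odd~$n$, if $G/H$ has a finite-volume Clifford-Klein form, then $H$ has a co-compact normal subgroup that is conjugate under $\On(2,n)$ to $\SO(1,n)$.
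\end{enumerate}
\end{thm}

\begin{rem}
We do not know whether $\SO(2,n)/\SO(1,n)$ has a finite-volume form when $n$ is odd. More generally, our results do not decide the pseudo-Riemannian hyperbolic spaces, so they do not settle Kobayashi's conjecture that a space with a compact form has a standard one \cite{Kob22}. For standard forms, restrictions on root spaces were found by Boche\'nski and Tralle~\cite{BT}.
\end{rem}

As in Margulis's work, we integrate matrix coefficients of $L^2(\Gamma\backslash G)$ over~$H$. Finite volume bounds these integrals from below. Properness bounds them from above, and the upper bound is unaffected by spreading the test function out, because $K$-bi-invariant measures commute. In the limit we obtain a positive harmonic function on $G/K$, whose boundary measure lies on Schubert cells. The scheme is analogous to Lloyd's theorem on perfect codes \cite{Llo}, as formulated by Delsarte~\cite{Del}.

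Section~\ref{prelims} collects the results that we quote. Section~\ref{general} establishes the two bounds and deduces Theorems~\ref{growth} and~\ref{tempered}. Section~\ref{roots} contains the proof of Theorem~\ref{main}. Section~\ref{examples} treats particular spaces, and Section~\ref{SO2n-sect} treats $\SO(2,n)$.

\section{Cartan projections and Poisson integrals} \label{prelims}

\begin{notation}
Fix a Cartan involution~$\theta$, with decomposition $\Lie g = \Lie k + \Lie s$ and maximal compact subgroup~$K$. Let $\Lie a \subset \Lie s$ be maximal abelian. We give $\Lie g$ the $K$-invariant inner product defined by $\theta$ and the Killing form. Define $\mu(g) \in \Lie a^+$ by $g \in K e^{\mu(g)} K$, and put $|g| = \|\mu(g)\|$. Then
\[ |g^{-1}| = |g| \qquad\text{and}\qquad \|\mu(xgy) - \mu(g)\| \le |x| + |y| . \]
Haar measures on compact groups have mass~$1$.
\end{notation}

A discrete subgroup $\Gamma$ acts properly on $G/H$ if and only if $\Gamma \cap CHC$ is finite for every compact set~$C$. We use two standard facts from \cite[Chaps.~I and~IV]{Hel}. First, finite $K$-bi-invariant measures on~$G$ commute under convolution. Second, if $H$ is reductive, then it has a maximal compact subgroup $K_H$, such that
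\begin{equation} \label{Haar}
\int_H \phi = \int_{K_H} \int_{\Lie b} \int_{K_H} \phi(k' e^X k) \, J_H(X) \, dk' \, dX \, dk ,
\qquad J_H(X) = \prod_{\alpha \neq 0} |\sinh \alpha(X)|^{\frac12 \dim \Lie h_\alpha},
\end{equation}
for a suitable Lebesgue measure~$dX$. If $H$ is $\theta$-stable and $\Lie b \subset \Lie s$, then we may take $K_H = K \cap H$.

\begin{notation}
Let $\B$ be the flag manifold of~$G$. Each point $\eta \in \B$ corresponds to a minimal parabolic subalgebra~$\Lie p_\eta$. The quotient inner products on $T_\eta \B = \Lie g/\Lie p_\eta$ form a $K$-invariant Riemannian metric. Let $j(g,\eta)$ be the absolute value of the Jacobian of $g \in G$ at~$\eta$, so that $j(xy,\eta) = j(x,y\eta)\, j(y,\eta)$. For a measure $m$ on~$\B$, put
\[ x \cdot m = x_* \bigl( j(x,\cdot)\, m \bigr) . \]
This defines an action of~$G$ on measures, which fixes the Riemannian measure.
\end{notation}

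\begin{thm}[Furstenberg \cite{Fur}, Karpelevich \cite{Kar}] \label{Poisson}
Let $\Psi \ge 0$ be a continuous, right $K$-invariant function on~$G$, such that $\int_K \Psi(gkx)\, dk = \Psi(g)$ for all $g,x \in G$. Then there is a unique finite positive measure $m$ on~$\B$ with $\Psi(g) = \int_\B j(g^{-1},\eta) \, dm(\eta)$.
\end{thm}

\begin{rem} \label{Poisson-rem}
We call $m$ the \emph{boundary measure} of~$\Psi$. The function $g \mapsto \Psi(x^{-1}g)$ has boundary measure $x \cdot m$, so the mass of $x \cdot m$ is $\Psi(x^{-1})$. If $\Psi$ is bounded, then $m$ is absolutely continuous. This follows by applying the theorem to $\sup \Psi - \Psi$ and using uniqueness.
\end{rem}

\begin{notation} \label{Bruhat}
Let $v \in \Lie a$. For an $(\ad v)$-invariant subspace $\Lie w$ of~$\Lie g$, write $\Lie w^+$, $\Lie w^0$, and $\Lie w^-$ for the sums of the eigenspaces with positive, zero, and negative eigenvalue. Let $U = \exp \Lie g^-$, let $L_v$ be the connected subgroup with Lie algebra~$\Lie g^0$, and let $K_v = K \cap L_v$. The Bruhat decomposition gives the following (see \cite{DKV}).
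\begin{itemize}
\item The set $\Z = \{\, \eta : v \in \Lie p_\eta \,\}$ is a disjoint union of finitely many compact submanifolds~$\Z_i$.
\item Each $\Z_i$ is an orbit of both $L_v$ and~$K_v$, and contains a point $\eta$ with $\Lie a \subset \Lie p_\eta$.
\item Each $U$-orbit in~$\B$ meets $\Z$ exactly once.
\end{itemize}
Thus $\B$ is the disjoint union of the locally closed submanifolds $\Cell_i = U \Z_i$.
\end{notation}

The next theorem is used only in Section~\ref{SO2n-sect}. It is the case of \cite[Thm.~1.1]{Oh} in which the strongly orthogonal system consists of a single root.

\begin{thm}[Oh] \label{decay}
Assume that $G$ is almost simple, of real rank at least~$2$, and let $\alpha_0$ be its highest restricted root. For each $c < 1/2$, there is a constant~$A$, such that
\[ |\langle \pi(g) f, f \rangle| \le A\, e^{-c\, \alpha_0(\mu(g))} \|f\|^2 \]
for all $g \in G$ and every $K$-fixed vector~$f$ in a unitary representation $\pi$ with no nonzero invariant vectors.
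\end{thm}

\section{General results on finite-volume Clifford-Klein forms} \label{general}

\begin{assump} \label{standing}
Until the end of the proof of Theorem~\ref{growth}, the subgroup $H$ is closed, unimodular, and noncompact, and $\Gamma\backslash G/H$ is a finite-volume Clifford-Klein form. Let $V$ be the measure of the set~$F$ in Definition~\ref{CK-defn}. Put $\Omega = \Gamma \backslash G$, and let $\pi(g)f(y) = f(yg)$ be the regular representation on $L^2(\Omega)$.
\end{assump}

The group $H$ acts properly on~$\Omega$ and is not compact. So a compact subset of~$\Omega$ has infinitely many disjoint translates, and $\Omega$ has infinite volume. Hence $\pi$ has no nonzero invariant vectors.

\begin{lem} \label{lower}
If $f \in L^2(\Omega)$ is nonnegative and $\int_\Omega f = 1$, then $\int_H \langle \pi(h) f, f \rangle \, dh \ge 1/V$.
\end{lem}

\begin{proof}
Write $f(\Gamma g) = \sum_{\gamma \in \Gamma} \phi(\gamma g)$, with $\phi \ge 0$ a Borel function on~$G$. On $G/H$, define $\phi^H(gH) = \int_H \phi(gh)\, dh$ and $\Phi(x) = \sum_\gamma \phi^H(\gamma x)$. By properness, there is a Borel function $c \ge 0$ on $G/H$ with $\sum_\gamma c(\gamma x) = 1$ for all~$x$. Unfolding gives
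\[ \int c \le \int c(x) \sum_\gamma 1_F(\gamma x) \, dx = V, \qquad
1 = \int \phi^H = \int c\, \Phi , \]
and
\[ \int_H \langle \pi(h) f, f\rangle \, dh = \int \phi^H \Phi = \int c\, \Phi^2 . \]
Now apply the Cauchy-Schwarz inequality for the measure $c(x)\,dx$.
\end{proof}

\begin{notation}
Fix a nonnegative, $K$-invariant function $f_0 \in C_c(\Omega)$ with $\int f_0 = 1$. Fix $\kappa$ so large that $e^{-\kappa|g|}$ is integrable on~$G$, and let $\beta$ be the probability measure whose density is proportional to $e^{-\kappa |g|}$. For finite, positive, $K$-bi-invariant measures $\nu$ and~$\nu'$, put
\[ \chi_{\nu,\nu'}(g) = \bigl\langle \pi(g)\, \pi(\beta * \nu) f_0, \ \pi(\beta * \nu') f_0 \bigr\rangle . \]
\end{notation}

These functions are nonnegative and $K$-bi-invariant. Left translation by~$x$ changes the density of~$\beta$ by a factor of at most $e^{\kappa|x|}$. Therefore
\begin{equation} \label{Harnack-f}
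\pi(x)\pi(\beta) f \le e^{\kappa |x|} \pi(\beta) f \qquad \text{for every $f \ge 0$,}
\end{equation}
and every $\chi = \chi_{\nu,\nu'}$ satisfies the Harnack inequality
\begin{equation} \label{Harnack}
\chi(xgy) \le e^{\kappa(|x|+|y|)} \chi(g) .
\end{equation}

The point of the next lemma is that the bound does not depend on how widely $\nu$ and~$\nu'$ are spread.

\begin{lem} \label{upper}
Let $L$ be a closed subgroup of~$G$, with left Haar measure~$dl$. Assume that $L \subset CHC$, for some compact set~$C$. Then there is a constant~$N_L$, such that, for all $g$, $\nu$, and~$\nu'$,
\[ \int_L \chi_{\nu,\nu'}(gl) \, dl \le N_L \|\nu\| \, \|\nu'\| . \]
\end{lem}

\begin{proof}
Let $N_L = \sup_{y \in \Omega} \int_L f_0(yl) \, dl$. To see that this is finite, write $f_0(\Gamma g) = \sum_\gamma \phi(\gamma g)$, with $\phi \in C_c(G)$ supported in a compact set~$D$, and let $y = \Gamma x$. If $\gamma x l$ and $\gamma' x l'$ both lie in~$D$, then
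\[ \gamma (\gamma')^{-1} = (\gamma x l)(l^{-1} l')(\gamma' x l')^{-1} \in \Gamma \cap DCHCD^{-1} . \]
This set is finite, so the number of elements $\gamma$ that contribute to the integral is bounded independently of~$y$. For each of them, $\{\, l : \gamma x l \in D \,\}$ lies in a left translate of $L \cap D^{-1}D$. Thus $N_L < \infty$.

Restrict $dl$ to a compact subset of~$L$, translate it on the left by~$g$, and average it over~$K$ on both sides. Call the resulting measure~$\tau$. Then $\pi(\tau) f_0 \le N_L$ pointwise. Since $\tau$ commutes with $\beta * \nu$, the corresponding truncated integral is
\[ \bigl\langle \pi(\tau) \pi(\beta*\nu) f_0, \ \pi(\beta*\nu') f_0 \bigr\rangle
= \bigl\langle \pi(\tau) f_0, \ \pi(\beta*\nu)^* \pi(\beta*\nu') f_0 \bigr\rangle . \]
On the right, the second function is nonnegative and has integral $\|\nu\|\,\|\nu'\|$. This proves the bound for the truncated integral, and monotone convergence completes the proof.
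\end{proof}

\begin{notation} \label{psi-defn}
Choose a dense sequence $x_1, x_2, \ldots$ in~$G$. Let $\sigma_j$ be the $K$-bi-invariant probability measure on $K x_j K$. With all products and powers taken under convolution, put
\[ \nu_n = \beta^{n} \prod_{j=1}^n \frac{\sigma_j + \sigma_j^2 + \cdots + \sigma_j^n}{n}, \qquad
f_n = \pi(\beta * \nu_n) f_0, \qquad \psi_n = \chi_{\nu_n,\nu_n} . \]
Thus $\psi_n(g) = \langle \pi(g) f_n, f_n \rangle$.
\end{notation}

\begin{prop} \label{psi}
The functions $\psi_n$ have the following properties.
\begin{enumerate}
\item \label{psi-zero} $\|f_n\|_2 \to 0$, so $\psi_n \to 0$ uniformly.
\item \label{psi-bounds} $\int_H \psi_n \ge 1/V$, and $\int_H \psi_n(hg) \, dh \le N_H$ for all $g \in G$.
\item \label{psi-harmonic} For $n \ge j$, there is a function $\chi_{n,j}$ of the form $\chi_{\nu,\nu'}$, with $\int_H \chi_{n,j} \le 2N_H/n$, such that
\[ \Bigl| \int_K \psi_n(zgkx_j) \, dk - \psi_n(zg) \Bigr| \le e^{\kappa|g|} \chi_{n,j}(z) \qquad \text{for all $z,g \in G$.} \]
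\end{enumerate}
\end{prop}

\begin{proof}
(\ref{psi-zero}) The operator $T = \pi(\beta)$ is a self-adjoint contraction. So $T^{2n} f_0$ converges to a vector fixed by~$T^2$. The measure $\beta * \beta$ has full support, so strict convexity shows that this vector is $G$-invariant, hence zero. Therefore $\|f_n\|_2^2 \le \|T^n f_0\|_2^2 \to 0$.

(\ref{psi-bounds}) The lower bound is Lemma~\ref{lower}. Since $\psi_n(hg) = \psi_n(g^{-1}h^{-1})$ and $H$ is unimodular, the upper bound is Lemma~\ref{upper}.

(\ref{psi-harmonic}) The signed measure $\zeta = \sigma_j * \nu_n - \nu_n$ is $K$-bi-invariant and has total variation at most $2/n$. The difference to be estimated is $\langle \pi(zg) \pi(\beta * \zeta) f_0, f_n \rangle$. Take $\chi_{n,j} = \chi_{|\zeta|,\nu_n}$, and apply \eqref{Harnack-f} and Lemma~\ref{upper}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{tempered}}]
If there were a finite-volume form, then Proposition~\ref{psi} would give $1/V \le \int_H \psi_n \le \|q\|_1 \|f_n\|_2^2 \to 0$.
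\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{growth}}]
Suppose that there is a finite-volume form. For $X \in \Lie a$, put
\[ A_n(X) = \int_{\|\mu(h) - X\| \le 1} \psi_n(h) \, dh, \qquad
B_n(X) = \int_{\|\mu(l) - X\| \le R} \psi_n(l) \, dl . \]
Let $c_r$ be the volume of a ball of radius~$r$ in~$\Lie a$. By Fubini's theorem, Proposition~\ref{psi}, and Lemma~\ref{upper}, we have $\int_{\Lie a} A_n \ge c_1/V$ and $\int_{\Lie a} B_n \le c_R N_L$.

Fix $\epsilon > 0$. If $h$ and~$l$ lie in the two domains of integration, then \eqref{Harnack} and $K$-bi-invariance give $\psi_n(h) \le e^{\kappa(R+1)} \psi_n(l)$. Hence $A_n \le \epsilon\, e^{\kappa(R+1)} B_n$ outside a bounded set that does not depend on~$n$. On that bounded set, $A_n \to 0$ uniformly. Therefore $c_1/V \le \epsilon\, e^{\kappa(R+1)} c_R N_L$, which is false for small~$\epsilon$.
\end{proof}

\begin{cor} \label{rho}
Let $H$ and $L$ be noncompact, reductive subgroups of~$G$ that have a common maximal $\real$-split abelian subalgebra~$\Lie b$. If $\rho_L(X) > \rho_H(X)$ for all nonzero $X \in \Lie b$, then $G/H$ has no finite-volume Clifford-Klein form.
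\end{cor}

\begin{proof}
We may assume that $\Lie b \subset \Lie a$. Since $L = K_L e^{\Lie b} K_L$, we have $L \subset CHC$ for a compact set~$C$. Let $X \in \Lie a$, with $\vol_H(X,1) \neq 0$. The elements $Y \in \Lie b$ that contribute to $\vol_H(X,1)$ in~\eqref{Haar} lie within a bounded distance of the Weyl orbit of~$X$. So $\vol_H(X,1) \le A e^{2\rho_H(Y_0)}$, where $A$ is a constant and $Y_0$ is one of these elements.

Now integrate $J_L$ over the unit ball around~$Y_0$. A fixed proportion of this ball stays a fixed distance away from all root hyperplanes of~$L$. Hence $\vol_L(X,R) \ge c\, e^{2\rho_L(Y_0)}$, for suitable constants $R$ and $c > 0$. By homogeneity, $\rho_L(Y_0) - \rho_H(Y_0) \to \infty$ as $X \to \infty$. Thus $L$ outgrows~$H$.
\end{proof}

\section{The root spaces of $H$} \label{roots}

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
We use Assumption~\ref{standing} and Notation~\ref{psi-defn}. After conjugating, we may assume that $H$ is $\theta$-stable and that $\Lie b \subset \Lie a$. Let $\Sigma$ be the set of nonzero weights of $\Lie b$ on~$\Lie g$. It spans $\Lie b^*$, because $\Lie g$ is semisimple. All limits in~$n$ are taken along one fixed nonprincipal ultrafilter.

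\step{1}{We attach a harmonic function $\Psi$ to each nonzero $v \in \Lie b$.}
We use Notation~\ref{Bruhat}. Let $\Lie b_0$ be the intersection of the kernels of those $\alpha \in \Sigma$ that vanish at~$v$, and let $\Lie b_1$ be its orthogonal complement in~$\Lie b$. Note that $L_v$ centralizes $\Lie b_0$, and that $v$ is generic exactly when $\Lie b_1 = 0$. Put
\begin{gather*}
\Lie b_0(R) = \{\, X \in \Lie b_0 : \text{$\alpha(X) \ge R$ for all $\alpha \in \Sigma$ with $\alpha(v) > 0$} \,\}, \\
\delta(X) = \tr (\ad X|_{\Lie h^+}), \qquad
J_1(X) = \prod_{\alpha \in \Sigma,\ \alpha(v) = 0} |\sinh \alpha(X)|^{\frac12 \dim \Lie h_\alpha} .
\end{gather*}
Suppose that $X \in \Lie b_0$ and $Y \in \Lie b_1$, and that $\alpha(X+Y) \ge 1$ whenever $\alpha(v) > 0$. Then
\begin{equation} \label{J-compare}
4^{-\dim \Lie h} \, e^{\delta(X+Y)} J_1(Y) \le J_H(X+Y) \le e^{\delta(X+Y)} J_1(Y) .
\end{equation}

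For a function $\chi = \chi_{\nu,\nu'}$, define
\[ I_R(\chi; g) = \int_{\Lie b_0(R)} \chi(e^X g) \, e^{\delta(X)} \, dX . \]
Let $D \subset \Lie b_1$ be compact. For all $R$ that are large enough in terms of~$D$, formulas \eqref{Haar} and~\eqref{J-compare} give
\begin{equation} \label{I-bound}
\int_D \int_{K_H} I_R(\chi; e^Y k g) \, e^{\delta(Y)} J_1(Y) \, dk \, dY \le 4^{\dim \Lie h} \int_H \chi(hg) \, dh .
\end{equation}
(When $\Lie b_1 = 0$, integration over $\Lie b_1$ means evaluation at~$0$, and $J_1 = 1$.) By~\eqref{Harnack}, we also have
\begin{equation} \label{I-Harnack}
I_R(\chi; gx) \le e^{\kappa|x|} I_R(\chi; g) .
\end{equation}
Taking $D$ to be the unit ball and $g = e$, we obtain constants $R_0$ and~$A_0$ with
\begin{equation} \label{I-finite}
I_R(\chi; e) \le A_0 \int_H \chi \qquad \text{for $R \ge R_0$.}
\end{equation}
We may therefore define
\[ \Psi(g) = \lim_{R \to \infty} \lim_n I_R(\psi_n; g) , \]
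where the outer limit is decreasing. By \eqref{I-Harnack} and~\eqref{I-finite}, both limits are uniform on compact sets. So $\Psi$ is continuous, nonnegative, and right $K$-invariant. We claim that
\begin{align}
\Psi(xg) &= \Psi(g) && \text{for $x \in K_v U$,} \label{Psi-inv} \\
\Psi(e^X g) &= e^{-\delta(X)} \Psi(g) && \text{for $X \in \Lie b_0$,} \label{Psi-cov} \\
\int_K \Psi(gkx) \, dk &= \Psi(g) && \text{for $x \in G$,} \label{Psi-harm}
\end{align}
and that, for all $g \in G$,
\begin{equation} \label{Psi-bound}
\int_{\Lie b_1} \int_{K_H} \Psi(e^Y k g) \, e^{\delta(Y)} J_1(Y) \, dk \, dY \le 4^{\dim \Lie h} N_H .
\end{equation}

Invariance under $K_v$ holds because $K_v$ centralizes~$\Lie b_0$. For $u \in U$, the element $e^X u e^{-X}$ tends to the identity as $R \to \infty$, uniformly for $X \in \Lie b_0(R)$. So \eqref{Harnack} gives invariance under~$U$. For~\eqref{Psi-cov}, note that a translate of $\Lie b_0(R)$ lies between $\Lie b_0(R+c)$ and $\Lie b_0(R-c)$, with $c$ independent of~$R$. Proposition~\ref{psi}(\ref{psi-harmonic}) and~\eqref{I-finite} prove \eqref{Psi-harm} for $x = x_j$, and the general case follows by continuity. Finally, \eqref{Psi-bound} follows from \eqref{I-bound} and Proposition~\ref{psi}(\ref{psi-bounds}).

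\step{2}{For some $v$, we have $\Psi(e) > 0$.}
Embed $\Lie b$ in the compact space $[-\infty,\infty]^\Sigma$ by $X \mapsto (\alpha(X))_\alpha$. The measures $\tau_n = \psi_n(e^X) J_H(X) \, dX$ have mass between $1/V$ and~$N_H$. Their weak limit $\tau$ is therefore a nonzero measure on the closure of~$\Lie b$. It gives no mass to $\Lie b$ itself, because $\psi_n \to 0$ uniformly.

Classify the remaining points of the closure by which of their coordinates are $+\infty$, finite, or $-\infty$. Each pattern that occurs is the pattern of signs ($+$, $0$, or~$-$) of the numbers $\alpha(v)$, for some nonzero $v \in \Lie b$. Indeed, take a sequence in~$\Lie b$ that converges to a point with the given pattern. Project it orthogonally to the common kernel of those $\alpha$ that stay finite. This moves each term a bounded distance, so any late term of the new sequence serves as~$v$.

There are finitely many patterns. So we can choose $v$ and~$M$, such that $\tau(S) > 0$, where $S$ consists of the points that have the pattern of~$v$ and whose finite coordinates lie in $(-M,M)$. For each~$R$, the conditions
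\[ |\alpha| < M \ \text{ if $\alpha(v) = 0$}, \qquad \alpha > R \ \text{ if $\alpha(v) > 0$} \]
define an open set $O_R \supset S$. Hence $\lim_n \tau_n(O_R) \ge \tau(S)$.

If $X + Y \in O_R$, with $X \in \Lie b_0$ and $Y \in \Lie b_1$, then $Y$ lies in a fixed bounded set, and $X \in \Lie b_0(R-c)$ for a fixed~$c$. By \eqref{J-compare} and~\eqref{Harnack}, we have $\tau_n(O_R) \le A\, I_{R-c}(\psi_n;e)$ for large~$R$, with $A$ independent of $n$ and~$R$. Thus $\Psi(e) \ge \tau(S)/A > 0$. We fix this~$v$ for the rest of the proof.

\step{3}{We determine the boundary measure of~$\Psi$.}
Let $m \neq 0$ be the measure provided by \eqref{Psi-harm} and Theorem~\ref{Poisson}. From \eqref{Psi-inv}, \eqref{Psi-cov}, and uniqueness, we have
\begin{equation} \label{m-inv}
x \cdot m = m \quad (x \in K_v U), \qquad e^X \cdot m = e^{\delta(X)} m \quad (X \in \Lie b_0).
\end{equation}

Let $\eta \in \Z$ and $l \in L_v$. The tangent space $\Lie g/\Lie p_\eta$ is the orthogonal sum of $\Lie g^-/\Lie p_\eta^-$, $\Lie g^0/\Lie p_\eta^0$, and $\Lie g^+/\Lie p_\eta^+$. The first two summands are the tangent spaces of $U\eta$ and~$\Z$. The element $l$ respects this decomposition, so $j(l,\eta)$ factors as $j^-(l,\eta)\, j^0(l,\eta)\, j^+(l,\eta)$.

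A unipotent element has Jacobian~$1$ at its fixed points. So the formula
\[ w(u\eta) = j(u,\eta) \qquad (u \in U,\ \eta \in \Z) \]
defines a positive function on~$\B$, which is continuous on each~$\Cell_i$. The cocycle identity gives
\begin{equation} \label{w}
w(x\xi) = j(x,\xi)\, w(\xi) \quad (x \in K_v U,\ \xi \in \B), \qquad
j(l,u\eta)\, w(u\eta) = j(l,\eta)\, w(lu\eta) .
\end{equation}
Let $\lambda_\eta$ be the $U$-invariant measure on $U\eta$ whose density at~$\eta$ is the Euclidean one. Put
\[ m_\eta = w \lambda_\eta \qquad\text{and}\qquad m_i = \int_{\Z_i} m_\eta \, d\eta , \]
where $d\eta$ is the Riemannian measure on~$\Z_i$.

By \eqref{m-inv} and~\eqref{w}, the restriction of $m/w$ to~$\Cell_i$ is a $K_vU$-invariant Radon measure. The same is true of $m_i/w$. Since $K_v U$ is transitive on~$\Cell_i$, the two are proportional. Therefore
\[ m = \sum_i c_i m_i, \qquad \text{with $c_i \ge 0$.} \]
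The mass of $m_\eta$ is constant on~$\Z_i$, by $K_v$-invariance, and it is finite if $c_i > 0$.

We have $l_* \lambda_\eta = j^-(l,\eta)^{-1} \lambda_{l\eta}$. So \eqref{w} gives $l \cdot m_\eta = j^0(l,\eta)\, j^+(l,\eta)\, m_{l\eta}$. Since $j^0$ is the Jacobian of~$l$ on~$\Z_i$, a change of variable yields
\begin{equation} \label{l-action}
l \cdot m_i = \int_{\Z_i} j^+(l, l^{-1}\eta) \, m_\eta \, d\eta .
\end{equation}
Apply this to $l^{-1}$, and take total masses (see~\ref{Poisson-rem}). We obtain a measure $\lambda$ on~$\Z$, of mass $\Psi(e)$, such that
\begin{equation} \label{Psi-Levi}
\Psi(l) = \int_\Z j^+(l,\eta)^{-1} \, d\lambda(\eta) \qquad \text{for all $l \in L_v$.}
\end{equation}

\step{4}{The element $v$ is generic.}
Let $\omega_\eta$ be a unit vector in the top exterior power of~$\Lie p_\eta^+$. Then
\[ j^+(l,\eta)^{-1} = \frac{\|\Ad(l)\, \omega_\eta\|}{|\det (\Ad l|_{\Lie g^+})|} . \]
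For $Y \in \Lie b$, the operator $\Ad e^Y$ is symmetric, so $\|\Ad(e^Y)\omega_\eta\| \, \|\Ad(e^{-Y})\omega_\eta\| \ge 1$. Thus the product of $e^{\delta(Y)} j^+(e^Y,\eta)^{-1}$ and $e^{-\delta(Y)} j^+(e^{-Y},\eta)^{-1}$ is at least~$1$, and their sum is at least~$2$. By~\eqref{Psi-Levi}, it follows that
\[ \Psi(e^Y)\, e^{\delta(Y)} + \Psi(e^{-Y})\, e^{-\delta(Y)} \ge 2 \Psi(e) . \]
The function $J_1$ is even. So \eqref{Psi-bound}, with $g = e$, implies that $\int_{\Lie b_1} J_1 < \infty$. A product of functions $|\sinh \alpha|$, possibly empty, is not integrable on a nonzero vector space on which no $\alpha$ vanishes identically. Hence $\Lie b_1 = 0$.

Now $L_v$ centralizes~$\Lie b$, so $\Lie b \subset \Lie p_\eta$ for all $\eta \in \Z$. Moving $v$ slightly changes none of the objects above. So we may assume that distinct weights of~$\Lie b$ take distinct values at~$v$.

\step{5}{We find $\Lie p$.}
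Fix $i$ with $c_i > 0$. Compare \eqref{m-inv} with~\eqref{l-action}, for $l = e^v$. This gives
\begin{equation} \label{trace}
\tr \bigl( \ad v|_{\Lie g^+/\Lie p_\eta^+} \bigr) = \tr \bigl( \ad v|_{\Lie h^+} \bigr) \qquad \text{for all $\eta \in \Z_i$.}
\end{equation}

Because $\Lie b_1 = 0$, inequality~\eqref{Psi-bound} says that $g \mapsto \int_{K_H} \Psi(k^{-1}g) \, dk$ is bounded. Its boundary measure $\int_{K_H} k_* m \, dk$ is therefore absolutely continuous (see~\ref{Poisson-rem}). This measure gives positive mass to $K_H \Cell_i$. By Sard's theorem, the action map $K_H \times \Cell_i \to \B$ is a submersion at some point. By equivariance, we may take this point to be $(e, u\eta)$, with $u \in U$ and $\eta \in \Z_i$.

Put $\Lie p = \Lie p_\eta$ and $\Lie q = \Lie g^- + \Lie g^0$. The submersion property implies that $\Lie h + \Lie q + \Ad(u)\Lie p = \Lie g$. We have $\Lie h \subset \Lie h^+ + \Lie q$, and $u$ normalizes~$\Lie q$. Hence the linear map
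\[ T \colon \Lie h^+ \to W = \Lie g/(\Lie q + \Lie p) \cong \Lie g^+/\Lie p^+, \qquad X \mapsto \Ad(u^{-1}) X \bmod (\Lie q + \Lie p), \]
is surjective.

Grade $\Lie h^+$ and~$W$ by the eigenvalues of $\ad v$. The operator $\Ad(u^{-1}) - 1$ strictly lowers these eigenvalues. So $T$ is block triangular, and its diagonal blocks are the natural maps $\Lie h_\lambda \to \Lie g_\lambda/\Lie p_\lambda$.

For $t > 0$, let $a(t)$ and $b(t)$ be the numbers of eigenvalues in $[t,\infty)$ on $\Lie h^+$ and on~$W$, counted with multiplicity. Since $T$ is surjective and triangular, we have $a(t) \ge b(t)$. On the other hand, \eqref{trace} says that $\int_0^\infty a = \int_0^\infty b$. Both functions are left-continuous step functions, so $a = b$. Thus $T$ is bijective, and its diagonal blocks are square. Each diagonal block is therefore bijective, which is the assertion of the theorem.
\end{proof}

\section{Non-existence results for particular spaces} \label{examples}

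\begin{eg} \label{SL}
Let $G = \SL(n,\F)$, and let $H = \SL(m,\F)$ be the upper left block, where $2 \le m < n$. Let $e_1, \ldots, e_m$ be the diagonal entries on~$\Lie b$. Suppose that $v$ and~$\Lie p$ are as in Theorem~\ref{main}, and choose $i$ and~$k$ with $e_i(v) > 0 > e_k(v)$. Neither $e_i$ nor $-e_k$ is a root of~$H$, so $\Lie p$ contains $\Lie g_{e_i}$ and~$\Lie g_{-e_k}$. In particular, it contains the matrix units $E_{in}$ and~$E_{nk}$. Their bracket $E_{ik}$ then lies in $\Lie h_{e_i - e_k} \cap \Lie p$, a contradiction. So $G/H$ has no finite-volume form.
\end{eg}

\begin{proof}[{\bf Proof of Corollary~\ref{divisible}}]
We may assume that $H$ is not compact. Choose a maximal $\real$-split abelian subalgebra of~$\Lie p$ that contains~$\Lie b$. For $\lambda \neq 0$, both $\Lie g_\lambda$ and~$\Lie p_\lambda$ are sums of its root spaces. So their dimensions are divisible by the given integer, and the same holds for $\dim \Lie h_\lambda = \dim \Lie g_\lambda - \dim \Lie p_\lambda$ when $\lambda(v) > 0$. The algebras in the last assertion are the noncompact simple Lie algebras whose multiplicities are all even.
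\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{enlarge}}]
Let $(\F, r)$ be $(\real,2)$, $(\complex,2)$, and $(\real,4)$ in the three cases, respectively, and put $d = \dim_\real \F$. The algebra $\Lie b$ acts on $\F^{p+q}$ with nonzero weights $\pm e_1, \ldots, \pm e_b$, each of multiplicity~$r$. Because $G \neq G_0$, the zero weight space has dimension $k > r(a-b)$.

Suppose that $v$ and~$\Lie p$ are as in Theorem~\ref{main}. Let $\varepsilon$ be whichever of $\pm e_1$ is positive at~$v$. Identify $\Lie g_\varepsilon$ with the $k \times r$ matrices over~$\F$, and $\Lie g_{2\varepsilon}$ with the skew-Hermitian $r \times r$ matrices. The bracket is then
\[ [A,B] = A^* Q B - B^* Q A , \]
where $Q$ is the matrix of the nondegenerate Hermitian form on the zero weight space. We have $\dim_\real \Lie h_\varepsilon = dr(a-b)$, and $\dim_\real \Lie h_{2\varepsilon}$ is $1$, $3$, and~$3$ in the three cases. By the theorem, these are the codimensions of $\Lie p_\varepsilon$ in~$\Lie g_\varepsilon$ and of $\Lie p_{2\varepsilon}$ in~$\Lie g_{2\varepsilon}$.

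Consider the skew-Hermitian matrices~$\Lambda$, such that $\operatorname{Re} \tr (\Lambda S) = 0$ for all $S \in \Lie p_{2\varepsilon}$. One of them has rank at least~$2$. For $\F = \real$, any nonzero one will do. For $\F = \complex$, they form a $3$-dimensional subspace of $\Lie u(2)$, which must contain a nonzero element of $\Lie{su}(2)$, and such an element is invertible.

For this~$\Lambda$, the alternating form
\[ (A,B) \mapsto \operatorname{Re} \tr \bigl( \Lambda [A,B] \bigr) = 2 \operatorname{Re} \tr (\Lambda A^* Q B) \]
on $\Lie g_\varepsilon$ has kernel $\{\, A : A \Lambda = 0 \,\}$. So its rank is at least $2dk$. Since $\Lie p$ is a subalgebra, $\Lie p_\varepsilon$ is isotropic for this form, and hence has codimension at least $dk$. This contradicts $k > r(a-b)$.
\end{proof}

The compact case of the next result is due to Kobayashi \cite{Kob92}.

\begin{cor} \label{Grassmann}
Let $\F = \real$, $\complex$, or~$\quat$, and let $G = \SU(p,q;\F)$, with $p \ge q$ and $p + q \ge 3$. Let $H$ be the identity component of $G \cap \bigl( \U(p_1,q_1;\F) \times \U(p_2,q_2;\F) \bigr)$, where $p_1+p_2 = p$ and $q_1+q_2 = q$. If $H$ is noncompact and $G/H$ has a finite-volume Clifford-Klein form, then one of the two factors is isomorphic to $\U(p,q';\F)$, for some~$q'$, and the other is compact.
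\end{cor}

\begin{proof}
Put $d = \dim_\real \F$, $r_k = \min(p_k,q_k)$, and $r = r_1 + r_2$. The algebra $\Lie b$ acts on $r$ orthogonal hyperbolic planes, with weights $\pm y_1, \ldots, \pm y_r$, and acts trivially on their orthogonal complement. So $\Lie b$ is also a maximal split subalgebra for a subgroup $L \cong \SU(p,r;\F)$ of~$G$. For $\U(s,t;\F)$, the root multiplicities give
\[ 2\rho = 2d \sum_{i<j} \max\bigl( |y_i|,|y_j| \bigr) + \bigl( d|s-t| + 2(d-1) \bigr) \sum_i |y_i| . \]
Use the bound $2\max(|y_i|,|y_j|) \ge |y_i| + |y_j|$ when $i$ and~$j$ belong to different factors of~$H$. We get
\[ 2\rho_L - 2\rho_H \ge d \sum_{k=1}^2 \bigl( p - \max(p_k,q_k) \bigr) \sum_{i \text{ in factor } k} |y_i| . \]
By Corollary~\ref{rho}, some noncompact factor has $\max(p_k,q_k) = p$. The other factor is then compact.
\end{proof}

\section{Finite-volume Clifford-Klein forms of $\SO(2,n)/H$} \label{SO2n-sect}

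We use the following observation twice. Suppose that $H_1$ is a closed, co-compact subgroup of~$H$, and that both groups are unimodular. Then $H/H_1$ has a finite invariant measure, so a finite-volume form of $G/H$ yields one of $G/H_1$.

\begin{prop} \label{d=1}
Assume that $G$ is almost simple, of real rank at least~$2$. If $H$ is a closed, connected subgroup with $d(H) = 1$, then $G/H$ has no finite-volume Clifford-Klein form.
\end{prop}

\begin{proof}
A maximal compact subgroup $K_H$ of~$H$ is connected, and fixes a point of $H/K_H \approx \real$. So it acts trivially on $H/K_H$, and is normal in~$H$. Thus $H$ is unimodular and has a closed, co-compact one-parameter subgroup. We may therefore assume that $H = \exp(\real X)$. Let $X = X_e + X_h + X_n$ be the decomposition into commuting elliptic, hyperbolic, and nilpotent parts.

\medskip\noindent\emph{Case 1. Assume that $X_h \neq 0$.}
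Then $|\exp tX|$ grows linearly in~$|t|$. So does $\alpha_0(\mu(\exp tX))$, because $\alpha_0$ is positive on $\Lie a^+ \smallsetminus \{0\}$. By Theorem~\ref{decay}, the group $H$ is $(G,K)$-tempered, and Theorem~\ref{tempered} applies.

\medskip\noindent\emph{Case 2. Assume that $X_h = 0$.}
Then $X_n \neq 0$. Complete $X_n$ to an $\Lie{sl}_2$-triple, with $[Z,X_n] = 2X_n$, and let $L$ be the corresponding connected subgroup. It is closed and has finite center. For a suitable maximal compact subgroup~$K_L$, we have
\[ L = K_L \exp(\real_{\ge 0} Z) K_L, \qquad \exp(tX_n) \in K_L \exp(sZ) K_L \ \text{ when $|t| = 2\sinh s$.} \]
Hence $L \subset CHC$, for a compact set~$C$. Let $Z^+ \in \Lie a^+$ be conjugate to~$Z$. Then $\vol_H(Y,1)$ vanishes unless $Y$ is within a bounded distance of $sZ^+$, for some $s \ge 0$. In that case, $\vol_H(Y,1) = O(e^s)$, while \eqref{Haar} gives $\vol_L(Y,R) \ge c\, e^{2s}$ for suitable $R$ and $c > 0$. So $L$ outgrows~$H$, and Theorem~\ref{growth} applies.
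\end{proof}

\begin{prop} \label{L5}
For $n \ge 3$, the space $\SO(2,n)/L_5$ has no finite-volume Clifford-Klein form.
\end{prop}

\begin{proof}
The image of $\operatorname{diag}(e^t,e^{-t})$ in $L_5$ has Cartan projection $(4t,2t)$, on which $\alpha_0$ takes the value~$6t$. The density in~\eqref{Haar} is $\sinh 2t$. By Theorem~\ref{decay}, with $c = 2/5$, the group $L_5$ is $(G,K)$-tempered. Now apply Theorem~\ref{tempered}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{SO2n}}]
Suppose that $G/H$ has a finite-volume form. By \cite[Thm.~6.2]{OW}, a closed, connected, proper subgroup with this property satisfies one of two conditions. Either $d(H) \le 1$, or $H$ has a co-compact normal subgroup $H_1$ that is conjugate under $\On(2,n)$ to $\SO(1,n)$, $\SU(1,\lfloor n/2 \rfloor)$, or~$L_5$.

Since $H$ is noncompact, Proposition~\ref{d=1} excludes the first alternative. In the second, $G/H_1$ also has a finite-volume form. Proposition~\ref{L5} excludes $L_5$. For $n = 2m+1$, Corollary~\ref{enlarge} excludes $\SU(1,m)$. This proves that the stated conditions on~$H$ are necessary.

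Conversely, let $n$ be even. The spaces $G/\SO(1,n)$ and $G/\SU(1,n/2)$ have compact forms \cite[Thm.~6.1]{Kul}, \cite[Prop.~4.9]{Kob89}. The same discrete groups act properly and co-compactly on $G/H$, for any $H$ as in~(\ref{SO2n-list}).
\end{proof}

\begin{rem}
By \cite[Cor.~7.4]{OW}, a closed, connected, proper subgroup $H$ of $\SL(3,\real)$ must have $d(H) \le 1$ if $\SL(3,\real)/H$ has a finite-volume form. Proposition~\ref{d=1} now shows that $H$ must be compact.
\end{rem}

\end{document}
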